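# The Complexity of Approximating Directed Expansion

Claude

*Autonomous unpublished manuscript*

## Abstract

The conductance of a directed graph $G=(V,E)$ is

$$\phi(G)=\min_{\emptyset\ne S\subsetneq V}\frac{|E(S,V\setminus S)|}{\min\{\mathrm{vol}(S),\mathrm{vol}(V\setminus S)\}} .$$

A Cheeger-type algorithm of Lau, Tung and Wang finds a cut of conductance $O(\sqrt{\phi\log(1/\phi)})$. We prove that the exponent $1/2$ is optimal unless P = NP. For every $\gamma>0$ and every sufficiently small $\varepsilon$, it is NP-hard to tell whether $\phi\le\varepsilon$ or $\phi\ge\varepsilon^{1/2+\gamma}$. The graphs have absolutely bounded degree, so the same holds for directed vertex expansion. Square-root gaps for these problems were previously known only under the Small-Set Expansion Hypothesis.

The method also shows that recognizing undirected vertex expanders is NP-hard, which Louis, Raghavendra and Vempala had proved under that hypothesis.

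We start from the recent constant-factor hardness of Uniform Sparsest Cut. We amplify it using a reverse hypercontractive inequality, a layered directed gadget, and a multiscale Poincaré inequality for symmetric functions.

## 1 Introduction

Let $G=(V,w)$ be a directed graph with nonnegative arc weights. Write $\mathrm{cut}(S)$ for the weight of the arcs leaving $S$, and $\mathrm{vol}(S)$ for the sum of the in-degrees and out-degrees in $S$. The conductance $\phi(G)$ is the minimum of $\mathrm{cut}(S)/\min\{\mathrm{vol}(S),\mathrm{vol}(V\setminus S)\}$. Replacing the numerator by the number of out-neighbours of $S$ outside $S$, and volume by cardinality, gives directed vertex expansion. For an undirected graph we use the normalization of [LRV13],

$$\phi^{\mathsf V}(S)=|V|\cdot\frac{|N(S)|}{|S|\,|V\setminus S|},\qquad \phi^{\mathsf V}(G)=\min_S\phi^{\mathsf V}(S),$$

where $N(S)$ is the outer vertex boundary.

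For each of these parameters, the known algorithms whose guarantees do not depend on $|V|$ lose a square root. It is a basic question whether this loss belongs to the algorithms or to the problems.

**Problem 1.1.** Is there a constant $c<1/2$ such that, for all small $\varepsilon$, graphs of expansion at most $\varepsilon$ can be distinguished in polynomial time from graphs of expansion at least $\varepsilon^{1-c}$?

We show that for directed graphs the answer is no, unless P = NP.

**Related Work.** For undirected graphs, Cheeger's inequality [AM85, Alo86] gives a cut of conductance $O(\sqrt\phi)$. Louis, Raghavendra and Vempala [LRV13] obtained vertex expansion $O(\sqrt{\phi^{\mathsf V}\log d})$ in graphs of maximum degree $d$; see [KLT22] for a spectral treatment. Lau, Tung and Wang [LTW23] extended the theory to directed graphs, where they obtain conductance $O(\sqrt{\phi\log(1/\phi)})$. In terms of the number of vertices, the ratio $O(\sqrt{\log|V|})$ is known for edge expansion [ARV04], vertex expansion [FHL08] and directed expansion [ACMM05].

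Under standard assumptions, lower bounds were long limited to excluding an approximation scheme [AMS07]. A recent preprint of OpenAI [Ope26a] proves that Uniform Sparsest Cut is NP-hard to approximate within every constant factor. Bonnet [Bon26] extended this to treewidth and related parameters. These are the closest earlier results. Their statements do not relate the approximation factor to the size of the optimum, so they give no gap of the form $\varepsilon$ versus $\varepsilon^{1-c}$, for any $c>0$.

**Small-Set Expansion Hypothesis.** This hypothesis of Raghavendra and Steurer [RS10] says that it is NP-hard to tell whether a graph has a small set that barely expands, or whether all sets of that size expand almost perfectly. Under it, Raghavendra, Steurer and Tulsiani [RST12] proved the gap $\varepsilon$ versus $\Omega(\sqrt\varepsilon)$ for edge expansion. Under the same hypothesis, [LRV13] proved the gap $\varepsilon$ versus $\Omega(\min\{1,\sqrt{\varepsilon\log d}\})$ for vertex expansion.

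The hypothesis implies the Unique Games Conjecture, but no converse is known. The announced proof of that conjecture [Ope26b] therefore does not yield these gaps. We use neither the hypothesis nor the conjecture.

**Formal Statement of Results.** Our main theorem determines the exponent for directed graphs.

**Theorem 1.2.** *There is an absolute constant $\Delta$ with the following property. For every $\gamma>0$ and every sufficiently small $\varepsilon>0$, given an unweighted directed graph $G$ with all in-degrees and out-degrees at most $\Delta$, it is NP-hard to distinguish between:*

- **Yes:** $\phi(G)\le\varepsilon$;
- **No:** $\phi(G)\ge\varepsilon^{1/2+\gamma}$.

*The same holds for directed vertex expansion.*

Letting $\varepsilon$ decrease with the input size shows that the exponent in the ratio of [ACMM05] is optimal too.

**Corollary 1.3.** *For every $\gamma>0$, directed conductance has no polynomial-time $(\log|V|)^{1/2-\gamma}$-approximation, even in bounded degree, unless NP has quasi-polynomial time algorithms.*

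The analytic part of the proof also removes the hypothesis from the recognition theorem of [LRV13].

**Theorem 1.4.** *For every $\varepsilon>0$, given an undirected graph $G=(V,E)$, it is NP-hard to distinguish between:*

- **Yes:** *some $S$ with $|S|\le|V|/2$ has $\phi^{\mathsf V}(S)\le\varepsilon$;*
- **No:** *every nonempty proper subset $S$ has $\phi^{\mathsf V}(S)\ge1/6$.*

All three results rest on the hardness theorem of the preprint [Ope26a], in the form recorded by Bonnet (Theorem 3.1 below). It is the only complexity-theoretic input. We do not settle Problem 1.1 for undirected edge expansion, and we do not recover the precise dependence on $d$ in [LRV13].

## 2 Proof Overview

**Items and multisets.** An *item* is a tuple of vertices of a Sparsest Cut instance, divided into $n$ segments. If the instance has a sparse cut $Q$, call an item *alive* when each of its segments has unusually many entries in $Q$. This is a rare event.

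The main vertices of our graph are multisets of $R$ items, and the intended cut asks whether some item is alive. Its conductance will be about $1/R$. Multisets with this kind of intended cut were used in [RS10, RST12].

**Why directions help.** Suppose that the only move were to resample one item. Then the multisets containing a fixed item would also form a set of conductance about $1/R$, whatever the instance. We want to raise this to $1/\sqrt R$.

To do so, we add vertices in which a block of $k$ items has been *relaxed*, so that its items are more likely to be alive. An arc from a block to its relaxation almost never leaves the intended cut. Such arcs can therefore have weight $1$, while the arcs that delete the block have weight $1/k$. Any other cut must either pay for heavy arcs or grow along them, until it pays for many light arcs.

Rare conjunctions, and comparisons in which a conjunct is weakened or removed, are ideas from [Ope26a].

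**The gadget.** A segment can be relaxed in two ways. *Converting* it replaces each entry by an edge of the instance. *Dropping* it erases the segment. Conversion barely enlarges the intended cut. In a No instance, however, it makes every set that is not too small visible from a noticeable fraction of the converted segments. This follows from a reverse hypercontractive inequality, in the sense of [Bor82, MOS13].

Applying that inequality to a whole block would lose a large power of $R$. We instead relax one segment at a time, and choose a new set to follow after each step. The large loss is then paid only once, and only for one segment. When the set is too thin in a segment, we drop the segment.

**Combining the scales.** Suppose that a cut takes its minority value on a fraction $v$ of the blocks of size $k$, with the other items fixed. The gadget charges it about $\min\{v,1/k\}$. A stopping-time argument shows that these charges, summed over $k=1,2,4,\dots,\sqrt R$, are at least a constant times the variance of the cut divided by $\sqrt R$. This inequality is in the spirit of Talagrand's [Tal93].

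### 2.1 Notation

We identify a set with its indicator function. The *value* of a $\{0,1\}$-valued function on a directed graph is the weight of the arcs going from a $1$ to a $0$. Points of probability zero are omitted from all constructions. Constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute unless a subscript says otherwise.

### 2.2 Organization

Section 3 states the starting point, and Section 4 proves the two analytic inequalities. Section 5 builds the gadget, and Section 6 gives the reduction. Section 7 reduces the degree. Section 8 proves Theorem 1.2 and Corollary 1.3, and Section 9 proves Theorem 1.4.

## 3 Preliminaries

**Theorem 3.1** ([Ope26a], as stated in [Bon26, Lemma 3]). *For every integer $h'\ge1$ there is a polynomial-time reduction from 3SAT to undirected graphs with $\nu\ge2$ vertices and nonnegative rational weights $w$. The total weight is bounded by a constant depending only on $h'$, and:*

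- **Yes:** *some cut of weight at most $1$ has at least $\nu/40000$ vertices on each side;*
- **No:** *every vertex set $Q$ has $w(\partial Q)\ge h'|Q|(\nu-|Q|)/\nu^2$.*

We need a version in which the measure on vertices is the marginal of the measure on edges. Put $\rho_0=1/80000$.

**Proposition 3.2.** *For every integer $h\ge1$ there is a rational $\lambda\in(0,1]$ for which the following problem is NP-hard. The input is a symmetric distribution $P$ on $\Omega\times\Omega$, with marginal $\pi$, whose probabilities have a polynomially bounded common denominator. With $(u,v)\sim P$, distinguish between:*

- **Yes:** *some $Q\subseteq\Omega$ with $\rho_0\le\pi(Q)\le1/2$ contains exactly one of $u,v$ with probability at most $\lambda/h$;*
- **No:** *every $Q\subseteq\Omega$ has $\Pr[u\in Q,\ v\notin Q]\ge\lambda\,\pi(Q)\pi(\bar Q)$.*

*Proof.* Apply Theorem 3.1 with $h'=10h$ and round the weights up to multiples of $\nu^{-2}$. This adds at most $1/2$ in total. Let the integer $B\ge1$, depending only on $h$, bound the total weight. Let $\mu$ be the uniform measure and put $a(v)=\deg(v)/(2h'B)$, so that $a(\Omega)\le1/h'$.

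For every ordered pair $v\ne u$, add weight $h'a(v)\mu(u)$ to the edge $uv$. This adds at most $1$ in total. Call the new weights $w'$, and let $\pi$ be proportional to $\mu+a$, a measure whose total mass lies in $[1,2]$.

In the Yes case the cut has weight at most $5/2$, and both sides have $\pi$-measure at least $\rho_0$. In the No case,

$$w'(\partial Q)\ge h'\big[\mu(Q)\mu(\bar Q)+a(Q)\mu(\bar Q)+a(\bar Q)\mu(Q)\big]\ge\tfrac{h'}2\,\pi(Q)\pi(\bar Q).$$

The last step uses $a(Q)a(\bar Q)\le\min\{a(Q),a(\bar Q)\}\le a(Q)\mu(\bar Q)+a(\bar Q)\mu(Q)$.

The new degree of $v$ is at most $(2h'B+h')a(v)+\mu(v)\le6h'B\pi(v)$. Take $\lambda=1/(12B)$ and $P(u,v)=2\lambda w'(uv)/h'$ for $u\ne v$. The degree bound lets us fill in the diagonal so that the marginal is $\pi$. Both cases follow, as does the claim about denominators. ∎

Integrating over level sets, a No instance satisfies

$$\mathbb E_{(u,v)\sim P}|f(u)-f(v)|\ \ge\ \lambda\,\mathbb E_{u,u'\sim\pi}|f(u)-f(u')|\qquad\text{for all }f:\Omega\to\mathbb R, \tag{1}$$

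where $u,u'$ are independent.

We also use Hoeffding's inequality and two standard binomial estimates:

$$\Pr[\mathrm{Bin}(m,s)\ge b]\le\Big(\frac{ems}{b}\Big)^b,\qquad \Pr[\mathrm{Bin}(m,s)=j]\ge\frac1{m+1}\exp\Big(-\frac{(j-sm)^2}{ms(1-s)}\Big). \tag{2}$$

## 4 Isoperimetry in Product Spaces

### 4.1 The edge channel

Fix an integer $q$ and put $\zeta=2^{-\lfloor\lambda q/400\rfloor}$. For a pair $e=(u,v)$, define a distribution $K(e)$ on $\Omega$. With probability $1-\zeta$ it outputs a uniformly random one of $u,v$. With probability $\zeta$ it outputs a fresh sample from $\pi$, in which case we say that the entry is *resampled*.

On $e\in(\Omega^2)^r$ the channel acts independently in each coordinate. Write $Kf(e)=\mathbb E_{x\sim K(e)}f(x)$. If $e\sim P^r$ and $x\sim K(e)$, then $x\sim\pi^r$.

**Theorem 4.1.** *There is $q_0(\lambda)$ such that, for every No instance, every $q\ge q_0(\lambda)$, every $r$ and every nonzero $f:\Omega^r\to[0,\infty)$,*

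$$\mathbb E_{e\sim P^r}\ln Kf(e)\ \ge\ q\ln\mathbb E_{\pi^r}f^{1/q}.$$

The point is that $\ln(1/\zeta)$ is proportional to $\lambda q$. The first step is a version of the usual proof of Cheeger's inequality. Let $\Psi(x)=x^2/2$ for $|x|\le1$, and $\Psi(x)=|x|-1/2$ otherwise.

**Lemma 4.2.** *In a No instance, if $\xi:\Omega\to\mathbb R$ has median $0$, then*

$$\mathbb E_{(u,v)\sim P}\ln\cosh\frac{\xi(u)-\xi(v)}2\ \ge\ \frac1{40}\,\mathbb E\,\Psi(\lambda\xi).$$

*Proof.* Put $D=|\xi(u)-\xi(v)|$ and $\alpha=\min\{1,\max(|\lambda\xi(u)|,|\lambda\xi(v)|)\}$. The function $f=\mathrm{sign}(\xi)\Psi(\lambda\xi)$ has median $0$, so $\mathbb E|f(u)-f(u')|\ge\mathbb E|f|$. Also $|f(u)-f(v)|\le\lambda D\alpha$. Hence (1) gives $\mathbb E\Psi(\lambda\xi)\le\mathbb E[D\alpha]$.

For $x\ge0$ and $\alpha\in[0,1]$ we have $x\alpha\le\Psi(x)+\alpha^2/2$. Moreover $\alpha^2/2\le\Psi(\lambda\xi(u))+\Psi(\lambda\xi(v))$. Taking $x=4D$,

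$$\mathbb E\Psi(\lambda\xi)\le\tfrac14\mathbb E\Psi(4D)+\tfrac12\mathbb E\Psi(\lambda\xi).$$

Since $\Psi(4D)\le16\Psi(D)$, we get $\mathbb E\Psi(\lambda\xi)\le8\,\mathbb E\Psi(D)$. Finally, comparing derivatives shows that $\ln\cosh(D/2)\ge\Psi(D)/5$. ∎

*Proof of Theorem 4.1.* Put $A=\ln(1/\zeta)$. Choose $q_0$ so that every $q\ge q_0$ satisfies

$$\lambda q/800\le A\le\lambda q/400,\qquad q\ge80/\lambda^2,\qquad e^{A/2}\ge4q. \tag{3}$$

First let $r=1$, and normalize so that $\mathbb Ef=1$. Put $\tilde f=(1-\zeta)f+\zeta$ and $y=\ln\tilde f$. Then $y\ge-A$ and $\mathbb Ee^y=1$, so $y$ has a median $y_0\in[-A,\ln2]$. Put $\xi=y-y_0$. Since $Kf(u,v)=(\tilde f(u)+\tilde f(v))/2$, Lemma 4.2 gives

$$\mathbb E\ln Kf\ \ge\ \mathbb Ey+\tfrac1{40}\mathbb E\Psi(\lambda\xi). \tag{4}$$

Next, $\ln t\le t-1$ gives

$$q\ln\mathbb E\tilde f^{1/q}-\mathbb Ey\ \le\ \mathbb E\big[q(e^{\xi/q}-1-\xi/q)\big].$$

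We bound the integrand in two regions.

- Where $y\le3A$, we have $|\xi|\le4A\le\lambda q/100$. The integrand is at most $\xi^2/q$, which by (3) is at most $\min\{\lambda^2\xi^2,\lambda|\xi|\}/80\le\Psi(\lambda\xi)/40$.
- Where $y>3A$, we have $\xi>0$ and $f\ge\tilde f\ge12$. The integrand is at most $qe^{\xi/q}\le2q\tilde f^{1/2}\le2qe^{-3A/2}f\le\zeta f/2$.

Together with (4), this yields

$$q\ln\mathbb E\tilde f^{1/q}\ \le\ \mathbb E\ln Kf+\tfrac\zeta2\,\mathbb E[f\,1_{f\ge12}]. \tag{5}$$

By concavity, $\tilde f^{1/q}\ge(1-\zeta)f^{1/q}+\zeta$ and $\mathbb E\tilde f^{1/q}\le1$. Therefore

$$q\ln\mathbb E\tilde f^{1/q}-q\ln\mathbb Ef^{1/q}\ \ge\ q\zeta(1-\mathbb Ef^{1/q})=\zeta\,\mathbb E\big[f-1-q(f^{1/q}-1)\big].$$

As $q\ge2$, the last integrand is at least $(\sqrt f-1)^2$, which is at least $f/2$ when $f\ge12$. Combining this with (5) proves the case $r=1$.

For larger $r$, write $\|f\|=(\mathbb Ef^{1/q})^q$. This functional is concave on nonnegative functions. Let $K_1$ be the channel on the first coordinate, and put $F(x_1)=\|f(x_1,\cdot)\|$. By induction, concavity, and the case $r=1$, in that order,

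$$\mathbb E\ln Kf\ \ge\ \mathbb E_{e_1}\ln\|K_1f(e_1,\cdot)\|\ \ge\ \mathbb E_{e_1}\ln K_1F(e_1)\ \ge\ \ln\|F\|=\ln\|f\|.\qquad∎$$

**Corollary 4.3.** *Under the same assumptions, let $0<\delta\le1/2$ and $\eta=\delta^q$. Every $\mathcal V\subseteq\Omega^r$ of measure $a$ satisfies*

$$\mathbb E_e\min\Big\{1,\frac{K1_{\mathcal V}(e)}\eta\Big\}\ \ge\ \frac{\min\{1,a/\delta\}}{6\ln(1/\delta)}.$$

*Proof.* Apply Theorem 4.1 to $f=1_{\mathcal V}+\eta$, for which $\mathbb Ef^{1/q}\ge(1-a)\delta+a\ge\delta(1+a/(2\delta))$. This gives

$$\mathbb E\ln(1+K1_{\mathcal V}/\eta)\ \ge\ q\ln\big(1+a/(2\delta)\big)\ \ge\ \tfrac q3\min\{1,a/\delta\}.$$

For $0\le t\le1$ we have $\ln(1+t/\eta)\le2q\ln(1/\delta)\min\{1,t/\eta\}$, and the claim follows. ∎

### 4.2 Symmetric functions

Let $R$ be a power of $4$, and let $\mathcal K=\{1,2,4,\dots,\sqrt R\}$. Let $Z$ be a finite probability space and $\Phi:Z^R\to\{0,1\}$ a symmetric function. For $\omega\in Z^{R-k}$, let $v_k(\omega)$ be the probability of the less likely value of $\Phi(\omega,x)$, where $x\in Z^k$ is random.

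**Theorem 4.4.** $\displaystyle\ \mathrm{Var}(\Phi)\le3\sqrt R\sum_{k\in\mathcal K}\mathbb E_\omega\min\{v_k(\omega),1/k\}.$

*Proof.* Let $z\in Z^R$ be random, and consider the dyadic intervals $I\subseteq[R]$ with $|I|\in\mathcal K$. Write $z_{-I}$ for the coordinates outside $I$. Put $v_I=v_{|I|}(z_{-I})$, and let $c_I$ be a most likely value of $\Phi$ given $z_{-I}$.

Call $I$ *final* if $v_I\le1/|I|$ and no larger interval of our family containing $I$ satisfies the corresponding inequality. This event depends only on $z_{-I}$. Singletons always satisfy the inequality, so the final intervals partition $[R]$.

Let $D_I=\mathbb E[\Phi\mid z_{\le\max I}]-\mathbb E[\Phi\mid z_{<\min I}]$. Over the final intervals these differences telescope to $\Phi-\mathbb E\Phi$. Also $\mathbb E[D_I\mid z_{-I}]=0$. Hence

$$\mathrm{Var}(\Phi)=\sum_I\mathbb E\big[1_{I\text{ final}}\,(\Phi-c_I)\,D_I\big].$$

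Since $|D_I|\le1$, each of the $\sqrt R$ intervals of length $k=\sqrt R$ contributes at most $\mathbb E\min\{v_k,1/k\}$.

Now let $k<\sqrt R$, and let $I$ be the $i$-th interval of length $k$ from the right. Condition on $z_{<\min I}$. The centred conditional expectations of $\Phi$ given each of the $i$ remaining intervals are orthogonal. By symmetry they have equal norms, and one of them is $D_I$. Thus $\mathbb E[D_I^2\mid z_{-I}]\le1/(4i)$.

If $I$ is final, then $v_I\le1/k$ and its parent $I'$ has $v_{I'}>1/(2k)$. By Cauchy–Schwarz, $I$ contributes at most $\Pr[v_{2k}>1/(2k)]/(2\sqrt{ki})$. Summing over $i\le R/k$ gives at most

$$\frac{\sqrt R}k\Pr\Big[v_{2k}>\frac1{2k}\Big]\le2\sqrt R\;\mathbb E\min\Big\{v_{2k},\frac1{2k}\Big\}.$$

Summing over $k$ completes the proof. ∎

## 5 The Directed Gadget

**Parameters.** Fix $\gamma\le1/100$ with $1/\gamma$ an integer, and choose the following constants in order.

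- Put $C_0=19/\rho_0$, $g=C_0/\gamma$ and $h=64000\,g^3(C_0+1)/\gamma$.
- Take $\lambda$ from Proposition 3.2, and put $W=h/\lambda$.
- Take an integer $q\ge q_0(\lambda)$ so large that $W\le\zeta^{-1/2}$.
- Put $n_0=q/\gamma$ and $n=gn_0$.

All of these depend only on $\gamma$. Let $R$ be any power of $4$ that is sufficiently large in terms of $\gamma$, and put

$$L=\frac{\ln R}n,\qquad b=\Big\lceil\frac{WL}{40g^2}\Big\rceil,\qquad m=\Big\lceil\frac{(2bg)^2}L\Big\rceil .$$

For large $R$ we have $8m/W\le b$, $b\ge2C_0L$ and $36L\le m\le e^L-1$.

**Construction.** A *segment* is an element of $\Omega^m$, and an *item* is a sequence of $n$ segments. Items carry the measure $\pi^{mn}$. Fix $k\in\mathcal K$. A *block* is a $k\times n$ array of segments, whose rows are items. Its columns lie in $U=\Omega^{km}$.

A *type* is a word $\tau$ in the letters $\mathsf c$ (convert) and $\mathsf d$ (drop). It has length at most $n$ and contains at most $n_0$ letters $\mathsf d$. An array of type $\tau$ is $y=(y_1,\dots,y_n)$, where:

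- $y_i\in(\Omega^2)^{km}$, with measure $P^{km}$, if $\tau_i=\mathsf c$;
- $y_i=*$ if $\tau_i=\mathsf d$;
- $y_i\in U$, with measure $\pi^{km}$, if $i>|\tau|$.

The columns are independent. Arrays of the empty type are blocks.

> **The gadget $H_k$.** The vertices are a root $\bot$ and all pairs $(\tau,y)$. The pairs of empty type are the *inputs*. The arcs come in the following families. Within a family, the weight of an arc is its probability times the weight of the family.
>
> 1. *Entry arcs*, of weight $1$ for each type $\tau$. Sample $y$ of type $\tau$ and output $\bot\to(\tau,y)$.
> 2. *Exit arcs*, of weight $1/k$ for each type $\tau$. Sample $y$ of type $\tau$ and output $(\tau,y)\to\bot$.
> 3. *Relaxing arcs*, of weight $1$ for each nonempty type $\tau\sigma$ with last letter $\sigma$. Let $j=|\tau|$ and sample $y'$ of type $\tau\sigma$. Form $y$ by replacing column $j+1$ with a sample from $K(y'_{j+1})$ if $\sigma=\mathsf c$, or from $\pi^{km}$ if $\sigma=\mathsf d$. Output $(\tau,y)\to(\tau\sigma,y')$.

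There are at most $2^{n+3}$ families. In each of them, an endpoint other than the root is distributed according to the measure of its type.

**Proposition 5.1 (Completeness).** *In a Yes instance there is a set of "alive" items, of measure $p\in[R^{-C_0},R^{-2}]$, with the following property. For every $k\in\mathcal K$, some function on $H_k$ is $0$ at the root, is $1$ on exactly those inputs that have an alive row, and has value at most $2^{2n+3}R^{2\gamma}p$.*

*Proof.* Let $Q$ be the Yes set, let $s=\pi(Q)$, and put $T(t)=\Pr[\mathrm{Bin}(m,s)\ge t]$. Hoeffding's inequality, and (2) with $j=\lceil sm+2\sqrt{mL}\rceil$, give

$$T(sm+\sqrt{mL})\le e^{-2L},\qquad T(sm+2\sqrt{mL})\ge e^{-18L/\rho_0-L}\ge e^{-C_0L}.$$

Since $2bg\le\sqrt{mL}$, there is room for $g$ steps of length $2b$ between these two thresholds. One of the steps changes $T$ by a factor of at most $e^{C_0L/g}=e^{\gamma L}$. So there is a $t$ with

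$$p_1:=T(t)\in[e^{-C_0L},e^{-2L}],\qquad T(t-2b)\le e^{\gamma L}p_1 .$$

We define aliveness for each kind of segment.

- An ordinary segment is alive if at least $t$ of its entries lie in $Q$.
- A converted segment is alive if at least $t-b$ of its $m$ pairs meet $Q$.
- A dropped segment is always alive.

A row is alive if all $n$ of its segments are. Thus an item is alive with probability $p=p_1^n\in[R^{-C_0},R^{-2}]$. Our function is $1$ on exactly the arrays that have an alive row. Entry arcs contribute nothing to its value.

*Exit arcs.* A random pair has exactly one endpoint in $Q$ with probability at most $1/W$. By (2), more than $b$ of the $m$ pairs in a segment are of this kind with probability at most $2^{-b}\le p_1$. Otherwise, if the converted segment is alive, at least $t-2b$ of its first endpoints lie in $Q$.

A converted segment is therefore alive with probability at most $2e^{\gamma L}p_1$. A dropped segment is alive with probability $1\le e^{C_0L}p_1$. So a row of any type is alive with probability at most

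$$2^ne^{\gamma Ln}e^{C_0Ln_0}p=2^nR^{2\gamma}p .$$

There are $k$ rows and the family has weight $1/k$, so each exit family contributes at most this much.

*Relaxing arcs.* Dropping never kills a row. Conversion can kill a row only if more than $b$ entries of its segment were resampled. By (2) and (3), this has probability at most

$$(W\zeta)^b\le\zeta^{b/2}\le e^{-\lambda qb/1600}\le e^{-hqL/(64000g^2)}=R^{-C_0-1}.$$

Each relaxing family thus contributes at most $kR^{-C_0-1}\le p$. Summing over the families proves the proposition. ∎

**Proposition 5.2 (Soundness).** *Consider a No instance and any function $\Phi:V(H_k)\to\{0,1\}$. Let $v$ be the probability of the less likely value of $\Phi$ on a random input. Then $\Phi$ has value at least $R^{-2\gamma}\min\{v,1/k\}$.*

*Proof.* If $\Phi(\bot)=1$, the entry arcs of the empty type already contribute at least $v$. So assume that $\Phi(\bot)=0$. Let $\mathcal A_\tau=\{y:\Phi(\tau,y)=1\}$, and let $a\ge v$ be the measure of $\mathcal A_\emptyset$. We may assume that $a>0$. Put

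$$\delta=R^{-1/n_0},\qquad \eta=\delta^q=R^{-\gamma},\qquad \kappa=\frac1{12\ln(1/\delta)} .$$

For large $R$ we have $\delta,\kappa\le1/2$ and $(\kappa/4)^n\ge R^{-\gamma}$.

We build a type one letter at a time, maintaining the following invariant.

> The current type $\tau$ has length $j$ and contains $r$ letters $\mathsf d$. There is a set $\mathcal B\subseteq U^{n-j}$ of measure $\beta\ge a\,4^{-j}\delta^{-r}$ such that every $z\in\mathcal B$ satisfies $\Pr_c[(c,z)\in\mathcal A_\tau]\ge\kappa^j$. Here $c$ denotes the first $j$ columns.

Initially $\tau$ is empty and $\mathcal B=\mathcal A_\emptyset$.

*Termination.* Suppose that $j=n$. As $\mathcal B$ is nonempty, $\mathcal A_\tau$ has measure at least $\kappa^n$, and its exit arcs contribute at least $\kappa^n/k$. Suppose instead that $r=n_0$. Then $\mathcal A_\tau$ has measure at least $aR(\kappa/4)^n$, and its exit arcs contribute at least $a(\kappa/4)^n$, since $k\le R$. In both cases we are done.

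*One step.* Otherwise write $z=(x,z')$ with $x\in U$, and define

$$f(z')=\Pr_x[(x,z')\in\mathcal B],\qquad \mathcal V_{c,z'}=\{x:(x,z')\in\mathcal B,\ (c,x,z')\in\mathcal A_\tau\}.$$

Let $a_{c,z'}$ be the measure of $\mathcal V_{c,z'}$. The invariant gives

$$a_{c,z'}\le f(z'),\qquad \mathbb E_c\,a_{c,z'}\ge\kappa^jf(z'). \tag{6}$$

Call $z'$ *thin* if $0<f(z')<\delta$, and *thick* if $f(z')\ge\delta$. One of these two classes contributes at least $\beta/2$ to $\beta=\mathbb Ef$. Choose that class. Put $\sigma=\mathsf d$ if it is the thin class, and $\sigma=\mathsf c$ otherwise.

Consider a random relaxing arc from type $\tau$ to type $\tau\sigma$, conditioned on its last $n-j-1$ columns being $z'$. Let $s(z')$ be the probability that its head lies in $\mathcal A_{\tau\sigma}$. Let $\ell(z')$ be the probability that it goes from a $1$ to a $0$. Call a member $z'$ of the chosen class *good* if $s(z')\ge\kappa^{j+1}$, and *bad* otherwise. We claim that

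$$\ell(z')\ge\eta\,\kappa^{j+1}f(z')\qquad\text{for every bad }z'. \tag{7}$$

In the thin case the head is $(c,*,z')$. By (6),

$$\ell(z')\ge\mathbb E_c\big[a_{c,z'}1_{(c,*,z')\notin\mathcal A_{\tau\sigma}}\big]\ge f(z')\big(\kappa^j-s(z')\big)\ge\kappa^{j+1}f(z').$$

In the thick case the head is $(c,e,z')$. Given a head outside $\mathcal A_{\tau\sigma}$, the arc goes from a $1$ to a $0$ with probability at least $K1_{\mathcal V_{c,z'}}(e)$. Corollary 4.3 therefore gives

$$s(z')+\frac{\ell(z')}\eta\ \ge\ \mathbb E_{c,e}\min\Big\{1,\frac{K1_{\mathcal V_{c,z'}}(e)}\eta\Big\}\ \ge\ 2\kappa\,\mathbb E_c\min\Big\{1,\frac{a_{c,z'}}\delta\Big\}\ \ge\ 2\kappa^{j+1}.$$

The last step uses (6) and $\min\{1,a_{c,z'}/\delta\}\ge a_{c,z'}/f(z')$, which holds because $f(z')\ge\delta$. For bad $z'$ we get $\ell(z')\ge\eta\kappa^{j+1}$, which proves (7).

If the bad points contribute at least $\beta/4$ to $\mathbb Ef$, then by (7) this family of arcs contributes at least

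$$\eta\kappa^{j+1}\beta/4\ \ge\ a\eta(\kappa/4)^n\ \ge\ aR^{-2\gamma},$$

and we are done. Otherwise the good points contribute at least $\beta/4$. Their measure is then at least $\beta/4$ in the thick case, and at least $\beta/(4\delta)$ in the thin case. Taking them as the new $\mathcal B$ restores the invariant for $\tau\sigma$. The process ends within $n$ steps. ∎

## 6 Hardness Reduction from Sparsest Cut

> **Reduction.** The input is an instance $(\Omega,P)$ of Proposition 3.2. The output is a weighted directed graph $G$.
>
> 1. The *main vertices* are the multisets of $R$ items.
> 2. For each $k\in\mathcal K$ and each multiset $\omega$ of $R-k$ items, add a copy of $H_k$. Multiply its weights by the probability that $R-k$ independent items form $\omega$.
> 3. In this copy, identify each input $x$ with the main vertex consisting of $\omega$ and the rows of $x$.

Merge corresponding arc families over all $\omega$. Then $G$ has at most $M=2^{n+3}\log_2R$ families, each of weight at most $1$.

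For each $k$, the roots form a *layer*, and so do the vertices of each nonempty type. The main vertices form one more layer. Each layer has a natural probability measure, and each endpoint of a random arc from a family follows the measure of its layer. On the main layer this is the law of $R$ independent items, for every $k$.

**Theorem 6.1 (Completeness).** *In the Yes case, $\phi(G)\le R^{-1+3\gamma}$.*

*Proof.* If $\omega$ contains an alive item, put its entire copy of $H_k$ into $S$. In every other copy, use the function from Proposition 5.1. These choices agree on the main vertices: such a vertex lies in $S$ exactly when it contains an alive item. Thus

$$\mathrm{cut}(S)\le2^{2n+3}R^{2\gamma}p\log_2R .$$

On the main layer, $S$ has measure $1-(1-p)^R\in[Rp/2,\,1/2]$. The entry arcs of the empty type then show that both $S$ and its complement have volume at least $Rp/2$. The claim follows for large $R$. ∎

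**Theorem 6.2 (Soundness).** *In the No case, $\phi(G)\ge R^{-1/2-3\gamma}$.*

*Proof.* Fix $S$. Its restriction to the main layer is a symmetric function $\Phi$ of $R$ items. Put $\alpha=\mathbb E\Phi$. Applying Proposition 5.2 in every copy, and then Theorem 4.4,

$$\mathrm{cut}(S)\ \ge\ R^{-2\gamma}\sum_{k\in\mathcal K}\mathbb E_\omega\min\{v_k(\omega),1/k\}\ \ge\ \tfrac13R^{-1/2-2\gamma}\alpha(1-\alpha). \tag{8}$$

It remains to account for the volume of the other layers. Because of the entry and exit arcs, a random vertex of any given type is separated from its root with probability at most $k\,\mathrm{cut}(S)$. This includes the empty type. So the measure of $S$ in every layer is within $2\sqrt R\,\mathrm{cut}(S)$ of $\alpha$. Summing over both endpoints of all families, and using (8),

$$\min\{\mathrm{vol}(S),\mathrm{vol}(V\setminus S)\}\le2M\big(\min\{\alpha,1-\alpha\}+2\sqrt R\,\mathrm{cut}(S)\big)\le16MR^{1/2+2\gamma}\,\mathrm{cut}(S).$$

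For large $R$ we have $16M\le R^\gamma$, which finishes the proof. ∎

## 7 Reduction to Bounded Degree

We use the standard expander replacement [PY91].

**Proposition 7.1.** *From a loopless directed multigraph $G$ without isolated vertices, one can construct in polynomial time a simple directed graph $G'$ of absolutely bounded degree with $\phi(G')=\Theta(\phi(G))$.*

*Proof.* For every $d$ one can construct a graph on $d$ vertices with bounded degree and edge expansion at least an absolute constant $c_0>0$ (see [Alo21]). Replace each vertex of total degree $d$ by such a graph, with every edge directed both ways, and call it a *cloud*. Attach each original arc to its own vertex in each of its two clouds.

In $G'$, volume and cardinality agree up to a constant factor. A set $S\subseteq V(G)$ corresponds to a union of clouds with the same cut and with cardinality $\mathrm{vol}(S)$. Hence $\phi(G')=O(\phi(G))$.

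Conversely, take $S'\subseteq V(G')$ and round each cloud to its majority side. Suppose that this moves $j$ vertices and gives $S\subseteq V(G)$. Expansion of the clouds gives $c_0j\le\mathrm{cut}(S')$. Each moved vertex meets one original arc, so $\mathrm{cut}(S)\le\mathrm{cut}(S')+j$. Therefore

$$\phi(G)\min\{|S'|,|V(G')\setminus S'|\}\le\phi(G)\,j+\mathrm{cut}(S)=O(\mathrm{cut}(S')),$$

since $\phi(G)\le1$. ∎

## 8 Hardness of Directed Expansion

*Proof of Theorem 1.2.* Let $N$ be the size of the 3SAT instance. A vertex of the graph in Section 6 is described by $O(Rmn)=O_\gamma(R\log R)$ elements of $\Omega$, together with its layer. The number of vertices, the construction time, and a common denominator of the weights are all at most $N^{O_\gamma(R\log R)}$.

Clear the denominators to obtain a multigraph. It has no loops, since every arc joins different layers. Apply Proposition 7.1. By Theorems 6.1 and 6.2, the result $G'$ satisfies

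$$\textbf{Yes: }\ \phi(G')=O(R^{-1+3\gamma}),\qquad\textbf{No: }\ \phi(G')=\Omega(R^{-1/2-3\gamma}). \tag{9}$$

Given a small $\varepsilon$, let $R$ be the least power of $4$ with $R^{-1+4\gamma}\le\varepsilon$. The reduction then takes polynomial time, and (9) gives a gap of $\varepsilon$ versus $\varepsilon^{1/2+7\gamma}$. Since $\gamma$ can be arbitrarily small, this proves the statement for conductance.

In bounded degree, the number of arcs leaving a set and the number of its out-neighbours agree up to a constant factor. So (9) holds for directed vertex expansion as well. ∎

*Proof of Corollary 1.3.* Take $R=\Theta((\log N)^{1/\gamma})$. The reduction runs in quasi-polynomial time, and $\log|V(G')|\le R^{1+2\gamma}$ for large $N$. The ratio in (9) is $\Omega(R^{1/2-6\gamma})$, which exceeds $(\log|V(G')|)^{1/2-8\gamma}$. ∎

## 9 Hardness of Vertex Expansion

We now prove Theorem 1.4. The parameters in this section are independent of those in Section 5.

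Let $\theta>0$ be small in terms of $\varepsilon$. Apply Proposition 3.2 with $h=\lceil\theta^{-3}\rceil$, and put $W=h/\lambda$. Choose $q\ge q_0(\lambda)$ with $W\le\zeta^{-1/2}$, and set

$$m=\lceil(\theta W)^2\rceil,\qquad b=\lceil8m/W\rceil,\qquad \delta=10^{-3},\qquad D=3\delta^{-10q}.$$

> **Reduction.** Sample a *list* $(x^1,\dots,x^D)$ by drawing $e\sim P^m$ and then drawing each $x^i$ independently from $K(e)$. Build a bipartite graph with equally many vertices on each side. The left side has copies of each $x\in\Omega^m$, in number proportional to $\pi^m(x)$. The right side has copies of each list, in number proportional to its probability. Join every copy of a list to every copy of each of its members.

All probabilities have a polynomially bounded common denominator, so the graph has polynomial size. We normalize counting measure so that each side has measure $1$.

**Completeness.** Let $X(x)$ count the entries of $x$ that lie in the Yes set $Q$. Every value of $X$ has probability $O(1/\sqrt m)$. So there is a threshold $t$ for which $\mathcal V=\{X\ge t\}$ has measure in $[1/3,1/2]$.

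Let $S$ consist of the copies of elements of $\mathcal V$ and the copies of lists contained in $\mathcal V$. It has measure between $1/3$ and $1$. Its boundary consists of the lists meeting both $\mathcal V$ and its complement. Let $u$ be the tuple of first endpoints of $e$. A list can be in the boundary only if one of three events occurs.

- $|X(u)-t|\le2b$. This has probability $O(b/\sqrt m)=O(\theta)$.
- More than $b$ pairs of $e$ have exactly one endpoint in $Q$. This has probability at most $2^{-b}=O(\theta)$.
- Some $x^i$ has more than $b$ resampled entries. This has probability at most $De^{-\lambda qb/1600}$. Since $\lambda b\ge8\theta^2h\ge8/\theta$, it is $O(\theta)$ for small $\theta$.

Hence $\phi^{\mathsf V}(S)=O(\theta)$, which is at most $\varepsilon$ for small $\theta$.

**Soundness.** We first show that every $\mathcal V\subseteq\Omega^m$ of measure $a$ satisfies

$$\Pr[\text{a random list meets }\mathcal V]\ge\min\{4/5,\,4a\}. \tag{10}$$

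If $a\ge\delta$, Theorem 4.1 gives $\mathbb E\ln(1/K1_{\mathcal V})\le q\ln(1/\delta)$. By Markov's inequality, $K1_{\mathcal V}\ge\delta^{10q}$ with probability at least $9/10$. So the list meets $\mathcal V$ with probability at least $0.9(1-e^{-3})>4/5$.

If $a<\delta$, the probability is at least $\frac12\mathbb E\min\{1,D\,K1_{\mathcal V}\}$. By Corollary 4.3, this is at least $a/(12\delta\ln(1/\delta))\ge4a$. This proves (10).

Now fix $S$, and let $S'=V\setminus(S\cup N(S))$. No edge joins $S$ to $S'$. Let $N(S)$ have measure $\beta_1$ on the left and $\beta_2$ on the right, and put $\beta=\beta_1+\beta_2$. Let $Y$ be whichever of $S,S'$ has smaller measure on the left. Call its left measure $a$, so that $a\le1/2$, and call its right measure $a'$.

If a list has a copy in $Y$, then all copies of its first member lie in $Y\cup N(S)$. The first member of a random list has law $\pi^m$, so $a'\le a+\beta_1$. Also, every right vertex adjacent to $Y$ lies in $Y\cup N(S)$. Applying (10) to the elements that have a copy in $Y$ gives

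$$\min\{4/5,\,4a\}\le a'+\beta_2\le a+\beta .$$

Since $a\le1/2$, it follows that $\beta\ge3a/5$. Thus $Y$ has measure at most $2a+\beta\le5\beta$. One of $S$ and $V\setminus S$ is contained in $Y\cup N(S)$, and so has measure at most $6\beta$. Therefore

$$\phi^{\mathsf V}(S)\ \ge\ \frac{|N(S)|}{\min\{|S|,|V\setminus S|\}}\ \ge\ \frac16 .$$

This completes the proof of Theorem 1.4. ∎
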